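\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Filter}{\textsc{Filter}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\title{Robust regression beyond covariate filtering:\\ Minimax rates and computational barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider linear regression in dimension $p$ with heavy-tailed covariates, independent noise, and an $\epsilon$-fraction of adversarial contamination. For isotropic covariates with $k$ bounded moments, efficient estimators attain error $\epsilon^{1-1/k}$, and this rate has been regarded as statistically optimal. We show that it is not: the minimax rate is $\epsilon$, for every $k$ and every covariance matrix. The familiar rate is instead a computational barrier. Statistical query (SQ) algorithms cannot improve on it with substantially fewer than $p^{k/2+1}$ samples, even if only the responses are corrupted. We also locate the barrier for an unknown covariance of condition number $\kappa$. While $\epsilon\kappa$ is small, filtered Huber regression attains error $\epsilon^{1-1/k}+\sqrt{\epsilon(\kappa-1)}$ from a sample size nearly linear in $p$. No efficient SQ algorithm with subquadratic sample size does better, and none has bounded error once $\epsilon\kappa$ is large. Finally, for independent coordinates and for spherical designs, we show that filtering the \emph{signs} of the covariates gives error $\epsilon\sqrt{\log(1/\epsilon)}$ in polynomial time.
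\end{abstract}

\section{Introduction}

A regression data set can be unreliable in two ways: the covariates may have heavy tails, and some observations may have been replaced by an adversary. Pensia, Jog, and Loh~\cite{PJL} showed that a simple recipe handles both. One first discards a few points so that the empirical covariance of the covariates becomes small, and then runs Huber regression on the rest. For isotropic covariates with $k$ bounded moments and independent noise of variance $\sigma^2$, the error due to an $\epsilon$-fraction of contamination is $O(\sigma\epsilon^{1-1/k})$. Bakshi and Prasad~\cite{BP} obtained the same rate by a sum-of-squares method.

The dependence on $\epsilon$ has since been treated as settled. The exponent $1-1/k$ is optimal for mean estimation, and a lower bound in~\cite{BP} is cited in~\cite{PJL} as showing that it is optimal for regression. The questions left open in~\cite{PJL} concern covariance matrices far from the identity and noise that depends on the covariates.

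The analogy with mean estimation is misleading, however. A mean depends on the tails of a distribution, whereas a regression vector with independent noise is determined by the bulk. The adversary biases Huber regression in a direction $v$ by using points with unusually large $|v^Tx|$. A statistician who knew $v$ could ignore those points. The real difficulty is that there are exponentially many directions to check.

\subsection{Our contributions}

We show that the accepted rate reflects this search problem, and not a lack of information. Table~\ref{tab} summarizes the results for independent noise.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Covariates & Minimax & Polynomial time & SQ barrier up to\\
\midrule
Isotropic & $\epsilon$ & $\epsilon^{1-1/k}$ \cite{PJL} & $p^{k/2+1}$ samples\\
Condition number $\kappa\le c/\epsilon$ & $\epsilon$ & $\epsilon^{1-1/k}+\sqrt{\epsilon(\kappa-1)}$ & $p^2$ samples\\
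Condition number $\kappa\ge C/\epsilon$ & $\epsilon$ & no bound & $p^2$ samples\\
Isotropic and unconditional & $\epsilon$ & $\epsilon\sqrt{\log(1/\epsilon)}$ & \\
\bottomrule
\end{tabular}
\caption{Error in units of $\sigma$, up to constants. In the first three rows, the third column cannot be improved by efficient SQ algorithms below the sample size in the last column.}
\label{tab}
\end{table}

Our main result is the separation in the first row. Theorem~\ref{ThmMinimax} shows that the minimax rate is $\sigma\epsilon$, so no statistical lower bound of order $\sigma\epsilon^{1-1/k}$ holds under the assumptions of~\cite{PJL}. Theorem~\ref{ThmSQ} shows that $\sigma\epsilon^{1-1/k}$ is nevertheless the best error available to efficient SQ algorithms with substantially fewer than $p^{k/2+1}$ samples. In the hard instance, the covariates are uncorrupted and their first $k+1$ moments are exactly Gaussian.

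Theorems~\ref{ThmHuber} and~\ref{ThmSQ} extend this picture to every condition number. They identify the error up to constants, interpolating between the isotropic rate and $\sqrt{\epsilon\kappa}$, and they place the computational breakdown point at $\Theta(1/\kappa)$. Theorem~\ref{ThmDep} gives the corresponding tight rate $\sigma\sqrt{\epsilon\kappa}$ for dependent noise. In the regime of subquadratic sample size, this answers both of the questions from~\cite{PJL} mentioned above.

Theorem~\ref{ThmSign} shows that the barrier can be broken for the standard heavy-tailed designs, including independent Pareto coordinates and multivariate $t$ distributions. A polynomial-time estimator attains error $\sigma\epsilon\sqrt{\log(1/\epsilon)}$ for these designs without knowing the law of the covariates. This is the rate obtained in~\cite{PJL} for sub-Gaussian covariates.

Our lower bounds have two limitations. They hold in the SQ model, and are not reductions from a complexity assumption. They also stop at the sample sizes in Table~\ref{tab}; we do not determine what is possible with an arbitrary polynomial number of samples.

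\subsection{Related work}

The estimator in Theorem~\ref{ThmMinimax} is a variant of maximum regression depth~\cite{RH}. Gao~\cite{Gao} proved the rate $\sigma\epsilon$ for that estimator with Gaussian and elliptical designs under Huber contamination. We follow his argument and observe that it needs only a small-ball bound.

Sum-of-squares estimators~\cite{KKM,BP,ZJS} avoid any dependence on $\kappa$, but they use larger samples and need certifiable moment bounds. Such certificates exist for sub-Gaussian distributions~\cite{DHPT}, and for general distributions they are known with a dimension-dependent loss~\cite{HT}. Spectral estimators for heavy-tailed designs~\cite{CAT,JLST,ORT} do depend on $\kappa$; for example, \cite{ORT} tolerates contamination of order $\kappa^{-2}$. For Gaussian covariates, Adil et al.~\cite{ABCS} obtain error $\sigma\sqrt{\epsilon\kappa}$ when $\epsilon\kappa\lesssim1$, together with a matching SQ bound that extends the bound of~\cite{DKoS}. Thus Theorem~\ref{ThmSQ}(b) is known for $2\le\kappa\lesssim1/\epsilon$, and we include that range because one construction covers all $\kappa$. Corruption of the responses alone, with Gaussian covariates, is studied in~\cite{DGKPX}.

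Our lower bounds use the hidden-direction method, and the idea of correcting moments with polynomials, from~\cite{DKS,DKoS}. Replacing covariates by a bounded transformation goes back to Mallows~\cite{Mal}. The closest relative of Theorem~\ref{ThmSign} is the mean estimator for symmetric distributions in~\cite{NST}. Theorem~\ref{ThmDep} combines robust gradient descent~\cite{PSBR}, the uniform median-of-means bound of~\cite{Dep}, and the Gaussian rounding argument of~\cite{DL}.

\subsection{Organization}

Section~\ref{SecSetup} describes the model and the filter. Section~\ref{SecMinimax} derives the minimax rate, and Section~\ref{SecHuber} analyzes Huber regression for a general condition number. Section~\ref{SecSQ} proves the lower bounds. Sections~\ref{SecSign} and~\ref{SecDep} treat sign filtering and dependent noise, and Section~\ref{SecDisc} lists open questions.

\section{Background and problem setup}
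\label{SecSetup}

We write $\|v\|_\Sigma=\sqrt{v^T\Sigma v}$. The constants $c,C$, and those hidden in $\lesssim$, may depend on the parameters $k$ and $L$ below and on nothing else. We take $p\ge2$. For a failure probability $\tau\in(0,1)$, we set
\[
\eta=\sqrt{\frac{p+\log(2/\tau)}{n}},\qquad \xi=\frac{p\log p+\log(2/\tau)}{n}.
\]

\subsection{Linear model}

The clean data are $n$ i.i.d.\ copies of $(x,y)$, where $y=x^T\beta^*+z$.

\begin{assumption}
\label{AsCov}
We have $\E x=0$, and $\Sigma=\E xx^T$ satisfies $I\preceq\Sigma\preceq\kappa I$. For an even integer $k\ge4$ and all $v\in\R^p$, we have $(\E|v^Tx|^k)^{1/k}\le L\|v\|_\Sigma$.
\end{assumption}

\begin{assumption}
\label{AsNoise}
The noise $z$ is independent of $x$, with $\E z=0$ and $\E z^2\le\sigma^2$ for a known $\sigma>0$.
\end{assumption}

\begin{definition}
\label{DefCont}
The data $(x_i',y_i')_{i\le n}$ are \emph{$\epsilon$-corrupted} if an adversary who sees the clean sample $(x_i,y_i)_{i\le n}$ has overwritten at most $\epsilon n$ of its entries.
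\end{definition}

Upper bounds will be stated in $\|\cdot\|_\Sigma$ and lower bounds in the smaller norm $\|\cdot\|_2$, so all of them hold in both norms.

As in~\cite{PJL}, we may pair the observations and replace each pair by its difference divided by $\sqrt2$. This preserves $\beta^*$, $\Sigma$, and $\sigma$, changes $n$, $\epsilon$, and $L$ by constant factors, and makes the noise symmetric. In Sections~\ref{SecMinimax}, \ref{SecHuber}, and~\ref{SecSign}, we assume that this has been done.

Let $\gamma=4\sigma$, and define
\[
\psi(u)=\max\{-1,\min\{1,u/\gamma\}\},\qquad \bar\psi(u)=\E\psi(z+u).
\]
For symmetric noise, $\bar\psi$ is odd, nondecreasing, and $(1/\gamma)$-Lipschitz. Since $\P(|z|<\gamma/2)\ge3/4$, we also have
\begin{equation}
\label{EqSlope}
\bar\psi(u)-\bar\psi(u')\ge\frac{3(u-u')}{4\gamma}\qquad\text{for }-\gamma/2\le u'\le u\le\gamma/2.
\end{equation}
The Paley--Zygmund inequality gives the small-ball bound
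\begin{equation}
\label{EqSmallBall}
\P\left(|v^Tx|\ge\|v\|_\Sigma/2\right)\ge\pi_0:=\frac1{2L^4}\qquad\text{for all }v.
\end{equation}

The following standard fact combines the bound on VC dimension in~\cite{GJ}, the VC inequality~\cite[Section 8.3]{Ver}, and the bounded differences inequality.

\begin{lemma}
\label{LemVC}
Consider a family of events indexed by $O(p)$ real parameters. Suppose membership is decided by a fixed Boolean formula in $O(1)$ polynomial inequalities, each of degree at most two in the parameters. Then with probability at least $1-\tau$, the empirical frequency of every event in the family, over $n$ i.i.d.\ samples, is within $C\eta$ of its probability.
\end{lemma}

\subsection{Stability and filtering}

In what follows, $\alpha$ is rounded up so that $\alpha n$ is an integer.

\begin{definition}
\label{DefStable}
Given $a_1,\dots,a_n\in\R^p$, a set $G\subseteq[n]$ is \emph{$(\alpha,\theta)$-stable with respect to $\Sigma$} if $|G|\ge(1-\alpha)n$ and, whenever $\|v\|_\Sigma=1$,
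\[
\Big|\frac1n\sum_{i\in G}(v^Ta_i)^2-1\Big|\le\theta,\qquad
\frac1n\sum_{i\in S}(v^Ta_i)^2\le\theta\quad\text{for all }S\subseteq G\text{ with }|S|\le3\alpha n.
\]
\end{definition}

We use the following result, in the form in which it is quoted in~\cite{PJL}.

\begin{theorem}[Diakonikolas, Kane, and Pensia~\cite{DKP}]
\label{ThmDKP}
Let $a_1,\dots,a_n$ be i.i.d.\ vectors satisfying Assumption~\ref{AsCov} with $\Sigma=I$. Let $C\xi\le\alpha\le c$ and $\delta=C(\alpha^{1-1/k}+\sqrt\xi)$. With probability at least $1-\tau$, there is a set $G$ with $|G|\ge(1-\alpha)n$ such that every $G'\subseteq G$ with $|G'|\ge(1-4\alpha)|G|$ satisfies
\[
\Big\|\frac1{|G'|}\sum_{i\in G'}a_ia_i^T-I\Big\|_2\le\frac{\delta^2}{\alpha}.
\]
\end{theorem}

Apply the theorem to $a_i=\Sigma^{-1/2}x_i$, and compare the choices $G'=G$ and $G'=G\setminus S$. This shows that the clean covariates have an $(\alpha,\theta)$-stable set with respect to $\Sigma$, where
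\begin{equation}
\label{EqTheta}
\theta\lesssim\delta^2/\alpha\lesssim1.
\end{equation}

Our filter is a semidefinite program of the kind used in~\cite{CDG,ZJS}. For vectors $a_1,\dots,a_n$, let $\Filter((a_i),\alpha)$ be a solution of
\[
\text{minimize }\ \lambda_{\max}\Big(\frac1n\sum_iw_ia_ia_i^T\Big)\quad\text{subject to}\quad w\in[0,1]^n,\quad\sum_iw_i\ge(1-\alpha)n.
\]
We ignore the numerical error in solving convex programs, which can be made exponentially small in polynomial time.

\begin{lemma}
\label{LemFilter}
Let $I\preceq\Sigma\preceq\kappa I$, and let $G$ be $(\alpha,\theta)$-stable for $(a_i)$ with respect to $\Sigma$. Let $s_i,s_i'\in[-1,1]$, and suppose $(a_i',s_i')=(a_i,s_i)$ outside a set $O$ of size at most $\alpha n$. If $w=\Filter((a_i'),2\alpha)$ and $\|v\|_\Sigma=1$, then
\[
\Big|\frac1n\sum_{i=1}^nw_is_i'\,v^Ta_i'-\frac1n\sum_{i\in G}s_i\,v^Ta_i\Big|
\le\sqrt{3\alpha\theta}+\sqrt{2\alpha\big((\kappa-1)(1+\theta)+3\theta\big)}.
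\]
\end{lemma}

\begin{proof}
Let $G'=G\setminus O$. The indicator of $G'$ is feasible for the filter and has objective value at most $\kappa(1+\theta)$. Since $\|v\|_2\le1$, it follows that $\frac1n\sum_iw_i(v^Ta_i')^2\le\kappa(1+\theta)$.

For $i\in G$, put $t_i=1-w_i\mathbf 1\{i\in G'\}$. Then $t_i\in[0,1]$ and $\sum_{i\in G}t_i\le3\alpha n$, so $t$ is a convex combination of indicators of sets of size at most $3\alpha n$. Stability gives
\[
\frac1n\sum_{i\in G}t_i(v^Ta_i)^2\le\theta,\qquad\text{and hence}\qquad\frac1n\sum_{i\in G'}w_i(v^Ta_i)^2\ge1-2\theta.
\]
The indices outside $G'$, of which there are at most $2\alpha n$, therefore satisfy
\[
\frac1n\sum_{i\notin G'}w_i(v^Ta_i')^2\le(\kappa-1)(1+\theta)+3\theta.
\]
The difference to be bounded equals $\frac1n\sum_{i\notin G'}w_is_i'v^Ta_i'-\frac1n\sum_{i\in G}t_is_iv^Ta_i$. Applying the Cauchy--Schwarz inequality to each sum completes the proof.
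\end{proof}

\section{The minimax rate}
\label{SecMinimax}

We begin with an estimator that examines every direction separately. Define
\[
F_n(\beta,v)=\frac1n\sum_{i=1}^n\psi(y_i'-\beta^Tx_i')\,\sgn(v^Tx_i'),
\]
and let $\widehat\beta$ minimize $\sup_v|F_n(\beta,v)|$ up to an additive error of $1/n$.

\begin{theorem}
\label{ThmMinimax}
Suppose Assumptions~\ref{AsCov} and~\ref{AsNoise} hold, the data are $\epsilon$-corrupted, and $\epsilon+\eta\le c$. With probability at least $1-\tau$,
\[
\|\widehat\beta-\beta^*\|_\Sigma\lesssim\sigma\left(\epsilon+\sqrt{\frac{p+\log(2/\tau)}{n}}\right).
\]
\end{theorem}

\begin{remark}
The bound does not involve $\kappa$, and the proof uses the covariates only through~\eqref{EqSmallBall}. The term $\sigma\epsilon$ is necessary already for Gaussian data, because the models with $\beta^*=0$ and $\beta^*=\sigma\epsilon e_1$ are within total variation distance $\epsilon$ (see~\cite{Gao}). The theorem rules out a statistical lower bound of order $\sigma\epsilon^{1-1/k}$ for this class. It does not affect the upper bounds in~\cite{PJL,BP}.
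\end{remark}

\begin{proof}
Let $F(\beta,v)=\E[\psi(y-\beta^Tx)\sgn(v^Tx)]$. We have $\psi(u)=\E\sgn(u-U)$ for $U$ uniform on $[-\gamma,\gamma]$. Each summand of $F_n$ is thus an average over $U$ of differences of two indicators covered by Lemma~\ref{LemVC}, with parameters $(\beta,v,U)$. Corruption changes $F_n$ by at most $2\epsilon$. With probability at least $1-\tau$, we therefore have
\[
\sup_{\beta,v}|F_n(\beta,v)-F(\beta,v)|\le2\epsilon+C\eta.
\]
Symmetry and independence of the noise give $F(\beta^*,v)=0$ for all $v$. Consequently, $\sup_v|F(\widehat\beta,v)|\lesssim\epsilon+\eta$.

Now take $v=\Delta:=\beta^*-\widehat\beta$. By~\eqref{EqSlope} and~\eqref{EqSmallBall},
\[
F(\widehat\beta,\Delta)=\E_x|\bar\psi(x^T\Delta)|\ge\frac{3\pi_0}{8}\min\left\{\frac{\|\Delta\|_\Sigma}{\gamma},1\right\}.
\]
For $\epsilon+\eta\le c$, the minimum must be attained by its first argument, and the result follows.
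\end{proof}

\section{Huber regression with a general condition number}
\label{SecHuber}

We now turn to efficient estimation. Let $\alpha=\epsilon+C\xi$ and $w=\Filter((x_i'),2\alpha)$. The \emph{filtered Huber estimator} $\widehat\beta_H$ minimizes the convex function
\[
\cL(\beta)=\frac1n\sum_iw_i\,\ell(y_i'-\beta^Tx_i'),\qquad\text{where }\ell(u)=\int_0^u\psi(t)\,dt.
\]
This is a weighted form of the estimator in~\cite{PJL}. It does not require knowledge of $\kappa$.

\begin{theorem}
\label{ThmHuber}
Suppose Assumptions~\ref{AsCov} and~\ref{AsNoise} hold, the data are $\epsilon$-corrupted, and $\kappa(\epsilon+\xi)\le c$. With probability at least $1-\tau$,
\[
\|\widehat\beta_H-\beta^*\|_\Sigma\lesssim\sigma\left(\epsilon^{1-1/k}+\sqrt{\epsilon(\kappa-1)}+\sqrt{\frac{\kappa(p\log p+\log(2/\tau))}{n}}\right).
\]
\end{theorem}

\begin{proof}
We bound the gradient at $\beta^*$, and then show that the uncorrupted points alone supply enough curvature. Each of the events used below fails with probability at most $\tau/3$, after adjusting constants.

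\emph{Gradient.} Let $G$ be the stable set from~\eqref{EqTheta}, which depends only on the clean covariates. Conditionally on those covariates, the variables $\psi(z_i)$ are independent, centered, and bounded by one. Hoeffding's inequality and a net argument give
\[
\sup_{\|v\|_\Sigma=1}\Big|\frac1n\sum_{i\in G}\psi(z_i)\,v^Tx_i\Big|\lesssim\sqrt{1+\theta}\,\eta\lesssim\eta.
\]
Apply Lemma~\ref{LemFilter} with $s_i=\psi(z_i)$ and $s_i'=\psi(y_i'-x_i'^T\beta^*)$. Since $\alpha\theta\lesssim\delta^2$, we obtain
\[
B:=\sup_{\|v\|_\Sigma=1}|v^T\nabla\cL(\beta^*)|\lesssim\eta+\delta+\sqrt{\alpha(\kappa-1)}\lesssim\epsilon^{1-1/k}+\sqrt{\epsilon(\kappa-1)}+\sqrt{\kappa\xi}.
\]

\emph{Curvature.} Let $r_0=\gamma\sqrt{\pi_0}/4$, and suppose $\|\Delta\|_\Sigma=r\le r_0$. Consider the event
\[
E_\Delta=\{r/2\le|x^T\Delta|\le\gamma/2,\ |z|\le\gamma/2\}.
\]
By~\eqref{EqSmallBall} and Chebyshev's inequality, $\P(E_\Delta)\ge\frac34(\pi_0-4r^2/\gamma^2)\ge\pi_0/2$. By Lemma~\ref{LemVC}, simultaneously for all such $\Delta$, the uncorrupted points in $E_\Delta$ have total weight at least
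\[
(\pi_0/2-C\eta-3\alpha)n\ge\pi_0n/4.
\]
Because $\psi$ is nondecreasing, every point contributes a nonnegative amount to $\Delta^T(\nabla\cL(\beta^*+\Delta)-\nabla\cL(\beta^*))$. An uncorrupted point in $E_\Delta$ contributes $w_i(x_i^T\Delta)^2/(\gamma n)$. Hence
\[
\Delta^T\nabla\cL(\beta^*+\Delta)\ge\frac{\pi_0r^2}{16\gamma}-Br.
\]
Our assumption $\kappa(\epsilon+\xi)\le c$ ensures that $16\gamma B/\pi_0<r_0$. The radial derivative of $\cL$ is then positive on every sphere with radius in $(16\gamma B/\pi_0,r_0]$. By convexity, all minimizers lie within distance $16\gamma B/\pi_0$ of $\beta^*$.
\end{proof}

\section{Statistical query lower bounds}
\label{SecSQ}

An \emph{SQ algorithm with tolerance $t$} accesses a distribution $D$ on $\R^{p+1}$ by adaptively choosing functions $\Phi:\R^{p+1}\to[-1,1]$. For each one, it receives an arbitrary number within $t$ of $\E_D\Phi$. Answering such queries from data takes on the order of $t^{-2}$ samples, which is how tolerance is translated into sample size~\cite{FGRVX}.

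We say that the algorithm \emph{has error $r$} if it returns $\widehat\beta$ with $\|\widehat\beta-\beta^*\|_2\le r$, with probability at least $2/3$, whenever $D$ is within total variation distance $\epsilon$ of a model satisfying Assumptions~\ref{AsCov} and~\ref{AsNoise}. Note that the adversary of Definition~\ref{DefCont}, with budget $2\epsilon$, can produce an i.i.d.\ sample from any such $D$ except with probability $e^{-\Omega(\epsilon n)}$.

\begin{theorem}
\label{ThmSQ}
Fix an even $k\ge4$ and $L\ge\sqrt k$. There are constants $c,C>0$ for which the following holds. Fix $\epsilon\in(0,c]$, $\kappa\ge1$, and $\zeta\in(0,1/4)$, and let $(r,m)$ be given by one of these cases:
\begin{enumerate}
\item[(a)] $r=c\,\sigma\epsilon^{1-1/k}$ and $m=k+1$;
\item[(b)] $\kappa>1$, $r=c\,\sigma\sqrt{\epsilon(\kappa-1)}$, and $m=3$;
\item[(c)] $\epsilon(\kappa-1)\ge C$, $r$ is any fixed multiple of $\sigma$, and $m=3$.
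\end{enumerate}
For all sufficiently large $p$, no SQ algorithm that makes at most $\exp(p^{\zeta/(m+1)})$ queries of tolerance $p^{-(m+1)/4+\zeta}$ has error $r$. In case (a), this remains true if $\Sigma=I$ and only the responses are corrupted.
\end{theorem}

\begin{remark}
The tolerance corresponds to $p^{k/2+1-2\zeta}$ samples in case (a), and to $p^{2-2\zeta}$ samples in the other cases. Together, the three cases match Theorem~\ref{ThmHuber}. The covariates in case (a) have Gaussian fourth moments for every $k$. Letting $k$ grow therefore shows that, under a fourth moment assumption, no efficient SQ algorithm whose sample size is a fixed polynomial in $p$ attains error $\sigma\epsilon^{1-o(1)}$.
\end{remark}

By scaling, we take $\sigma=1$ in the proof.

\subsection{Hiding a direction}

Let $\phi$ be the standard normal density, and let $\mu_j$ be its $j^{\text{th}}$ moment. Given a density $A(s,y)$ on $\R^2$ and a unit vector $v$, let $D_v^A$ be the following law of $(x,y)$. The pair $(v^Tx,y)$ has density $A$, and the component of $x$ orthogonal to $v$ is an independent standard normal vector. The next lemma is the standard argument from~\cite{DKS,DKoS}.

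\begin{lemma}
\label{LemSQ}
Let $\nu$ be the $y$-marginal of $A$. Suppose $\int s^jA(s,y)\,ds=\mu_j\nu(y)$ for all $y$ and all $j\le m$, and suppose
\[
\chi:=\iint\frac{A(s,y)^2}{\phi(s)\nu(y)}\,ds\,dy-1<\infty.
\]
Fix $\lambda>0$, and let $p$ be sufficiently large. Then no SQ algorithm with the resources in Theorem~\ref{ThmSQ} can, for every $v$, use $D_v^A$ to find a vector within $\lambda/2$ of $\lambda v$ with probability $2/3$.
\end{lemma}

\begin{proof}
Let $D_0=N(0,I)\otimes\nu$ and $\Lambda_v=dD_v^A/dD_0-1$. In terms of the orthonormal Hermite polynomials $H_j$, moment matching gives $\Lambda_v=\sum_{j>m}c_j(y)H_j(v^Tx)$, with $\sum_j\E c_j(y)^2=\chi$. We have $\E[H_i(v^Tx)H_j(u^Tx)]=\mathbf 1\{i=j\}(v^Tu)^j$ under $D_0$. Therefore
\[
|\E_{D_0}\Lambda_v\Lambda_u|\le\chi\,|v^Tu|^{m+1}.
\]

Let $\rho=p^{-1/2+\zeta/(m+1)}$. Two random unit vectors satisfy $|v^Tu|\le\rho$ except with probability $2e^{-p\rho^2/2}$. Hence there is a set $V$ of $\lfloor e^{p\rho^2/5}\rfloor$ unit vectors with all pairwise inner products at most $\rho$ in absolute value. For large $p$, the tolerance $t$ satisfies $t^2\ge2\chi\rho^{m+1}$.

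Fix a query $\Phi$, and let $W$ be the set of $v\in V$ with $\E_{D_0}[\Phi\Lambda_v]>t$. By the Cauchy--Schwarz inequality,
\[
t^2|W|^2\le\E_{D_0}\Big(\sum_{v\in W}\Lambda_v\Big)^2\le\chi|W|+\chi\rho^{m+1}|W|^2.
\]
Thus $|W|\le2\chi/t^2\le\rho^{-(m+1)}$, and the same bound holds for $-\Phi$.

Now fix the randomness of the algorithm, and answer each of its $Q$ queries with the expectation under $D_0$. These answers are valid for all but $2Q\rho^{-(m+1)}$ of the vectors in $V$. The output is within $\lambda/2$ of $\lambda v$ for at most one $v\in V$. For $v$ uniform on $V$, the success probability is thus at most $(2Q\rho^{-(m+1)}+1)/|V|$, which tends to zero.
\end{proof}

Both constructions below use the Laplace density $f(z)=e^{-\sqrt2|z|}/\sqrt2$ for the noise. It has unit variance and satisfies
\begin{equation}
\label{EqLaplace}
e^{-2|t|}\le f(y-t)/f(y)\le e^{2|t|}.
\end{equation}
Let $u_R$ be the uniform density on $[-R,R]$. Let $q_0,\dots,q_m$ be the polynomials of degree at most $m$ that are dual to the monomials under $u_1$, and let $K\ge1$ bound all of them on $[-1,1]$. The functions
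\[
b_j^R(s)=R^{-j}q_j(s/R)\,u_R(s)
\]
then satisfy
\begin{equation}
\label{EqDual}
\int s^ib_j^R(s)\,ds=\mathbf 1\{i=j\}\quad(0\le i,j\le m),\qquad|b_j^R|\le KR^{-j}u_R.
\end{equation}

\subsection{Isotropic covariates}

We prove case (a), where $m=k+1$. The idea is to place mass $\epsilon$ at distance about $R\approx\epsilon^{-1/k}$ along the hidden direction. Changing the responses of those points can cancel a signal of size $\epsilon R$.

\emph{The covariates.} Choose $R$ so that $\epsilon R^k=\phi(1)/((m+1)K)$. For small $\epsilon$, we have $R\ge1$, and so $\epsilon R^2\le1$. Define
\[
g=\phi+\epsilon u_R-\sum_{j=0}^m\Big(\epsilon\int s^ju_R(s)\,ds\Big)\,b_j^1.
\]
Each coefficient in the sum is at most $\epsilon R^k$; the one with $j=k+1$ vanishes by symmetry. By~\eqref{EqDual}, the sum is supported on $[-1,1]$ and bounded there by $\phi(1)$. Hence
\begin{equation}
\label{EqG}
\epsilon u_R\le g\le2\phi+\epsilon u_R,
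\end{equation}
and $g$ is a probability density whose first $m$ moments are $\mu_1,\dots,\mu_m$.

Let $\lambda=c_1\epsilon R$ for a small constant $c_1\le1$, so that $\lambda R\le1$. Put $A_0(s,y)=g(s)f(y-\lambda s)$. Then $D_v^{A_0}$ is a linear model with $\beta^*=\lambda v$ and independent Laplace noise. All moments of $x$ up to order $k+1$ agree with those of $N(0,I)$. Thus Assumption~\ref{AsCov} holds with $\Sigma=I$ and $L=\sqrt k$.

\emph{The corruption.} Let $\nu$ be the $y$-marginal of $A_0$. For $1\le j\le m$, the error in the $j^{\text{th}}$ moment condition is
\[
e_j(y)=\int(s^j-\mu_j)A_0(s,y)\,ds=\int(s^j-\mu_j)\,g(s)\,\big(f(y-\lambda s)-f(y)\big)\,ds.
\]
By~\eqref{EqLaplace}, $|f(y-\lambda s)-f(y)|\le2\lambda|s|e^{2\lambda|s|}f(y)$. Using~\eqref{EqG} and $\lambda R\le1$, we get
\[
|e_j(y)|\lesssim\lambda\,(1+\epsilon R^{j+1})\,f(y).
\]
Define
\[
A(s,y)=A_0(s,y)-\sum_{j=1}^me_j(y)\,b_j^R(s).
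\]
By~\eqref{EqDual} and $\epsilon R^2\le1$,
\[
|A-A_0|\lesssim\lambda\,(R^{-1}+\epsilon R)\,u_R(s)f(y)\lesssim c_1\epsilon\,u_R(s)f(y).
\]
On the other hand, \eqref{EqLaplace} and~\eqref{EqG} give $A_0\ge e^{-2}\epsilon\,u_R(s)f(y)$. For small enough $c_1$, we conclude that $0\le A\le2A_0$ and $\iint|A-A_0|\le\epsilon$.

By~\eqref{EqDual}, $A$ has $y$-marginal $\nu$ and satisfies the moment conditions of Lemma~\ref{LemSQ}. Since $\int e_j(y)\,dy=0$, its $s$-marginal is still $g$. So $D_v^A$ arises from $D_v^{A_0}$ by changing only the response, with probability at most $\epsilon$.

Finally, \eqref{EqLaplace} gives $A\le2g(s)e^{2\lambda|s|}f(y)$ and $\nu\gtrsim f$. Together with~\eqref{EqG}, these show that $\chi$ is finite. Lemma~\ref{LemSQ} now applies with $\lambda\gtrsim\epsilon^{1-1/k}$, which proves case (a). \qed

\subsection{Unknown covariance}

We prove cases (b) and (c), where $m=3$. Let $a=\sqrt{3/\kappa}$, and put
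\[
A_0(s,y)=u_a(s)\,f(y-\lambda\sqrt\kappa\,s).
\]
Multiplying the covariates by $\sqrt\kappa$ turns $D_v^{A_0}$ into a linear model with $\beta^*=\lambda v$ and $\Sigma=\kappa I-(\kappa-1)vv^T$. The even moments of a uniform variable are at most those of a Gaussian with the same variance, so Assumption~\ref{AsCov} holds with $L=\sqrt k$. The rescaling is a fixed bijection and has no effect on SQ algorithms.

Choose $R$ so that $(1-\epsilon)u_a+\epsilon u_R$ has unit variance. This means
\[
\frac{R^2}{a^2}=\frac{\kappa-1+\epsilon}{\epsilon}\ge1.
\]
The mixture then has the same first three moments as $\phi$. Let $\nu$ be the $y$-marginal of $A_0$, and define
\begin{gather*}
e_j(y)=(1-\epsilon)\big(\E_{A_0}[s^j\mid y]-\E_{A_0}s^j\big),\\
A(s,y)=(1-\epsilon)A_0(s,y)+\nu(y)\Big[\epsilon u_R(s)-\sum_{j=1}^3e_j(y)\,b_j^R(s)\Big].
\end{gather*}
By~\eqref{EqDual}, $A$ has $y$-marginal $\nu$ and satisfies the moment conditions of Lemma~\ref{LemSQ}.

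It remains to check that the bracket is nonnegative. By~\eqref{EqLaplace}, the conditional density of $s$ given $y$ under $A_0$ is within a factor $e^{7\lambda}$ of $u_a$. Since $|s|\le a$, it follows that $|e_j(y)|\lesssim a^j\min\{\lambda,1\}$. Therefore
\[
\Big|\sum_{j=1}^3e_j(y)\,b_j^R(s)\Big|\lesssim\min\{\lambda,1\}\,\frac aR\,u_R(s).
\]
As $\epsilon R/a\ge\sqrt{\epsilon(\kappa-1)}$, the bracket is nonnegative whenever
\begin{equation}
\label{EqCond}
\min\{\lambda,1\}\le c_2\sqrt{\epsilon(\kappa-1)},
\end{equation}
for a small constant $c_2$. In that case, $A$ is a mixture of $A_0$ and an outlier distribution of weight $\epsilon$. Its conditional densities given $y$ are uniformly bounded and supported on $[-R,R]$, so $\chi$ is finite.

Taking $\lambda=c_2\sqrt{\epsilon(\kappa-1)}$ in Lemma~\ref{LemSQ} proves case (b). If $\epsilon(\kappa-1)\ge c_2^{-2}$, then~\eqref{EqCond} holds for every $\lambda$, which proves case (c). \qed

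\section{Filtering the signs of the covariates}
\label{SecSign}

A random vector is \emph{unconditional} if its law is unchanged when the sign of any one coordinate is flipped. After the pairing step, this holds for every design with independent coordinates. It also holds for every spherically symmetric design. For such covariates, the vector of signs has light tails in all directions at once, and it can replace $x$ in the estimating equation.

Let $\alpha=\epsilon+\eta$. The estimator is computed as follows:
\begin{enumerate}
\item Let $h_i'\in\{-1,1\}^p$ be the vector of signs of $x_i'$, using an independent random sign for each zero coordinate.
\item Compute $w=\Filter((h_i'),2\alpha)$, and initialize $\beta_0=\widehat\beta_H$.
\item For $t=0,\dots,T-1$, where $T=\lceil C\log(1/\alpha)\rceil$, set
\[
\beta_{t+1}=\beta_t+\frac\gamma n\sum_iw_i\,\psi(y_i'-\beta_t^Tx_i')\,h_i'.
\]
\end{enumerate}

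\begin{theorem}
\label{ThmSign}
Suppose Assumptions~\ref{AsCov} and~\ref{AsNoise} hold with $\Sigma=I$ and $k=4$, and the paired covariates are unconditional. Suppose the data are $\epsilon$-corrupted and $\epsilon+\xi\le c$. With probability at least $1-\tau$,
\[
\|\beta_T-\beta^*\|_2\lesssim\sigma\,\alpha\sqrt{\log(1/\alpha)},\qquad\text{where }\alpha=\epsilon+\sqrt{\frac{p+\log(2/\tau)}{n}}.
\]
\end{theorem}

\begin{remark}
The hard covariates in Theorem~\ref{ThmSQ}(a) have independent coordinates in any orthonormal basis that contains $v$. The same design is therefore easy in a known basis and hard in an unknown one.
\end{remark}

\begin{proof}
Let $h_i$ be the sign vectors of the clean covariates. By unconditionality, $h$ is uniform on $\{-1,1\}^p$ and independent of the magnitudes of the coordinates of $x$. We compare the update with its population version, and then show that the latter is a contraction.

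\emph{Stability.} Standard bounds for sub-Gaussian matrices~\cite[Theorems 4.4.5 and 4.6.1]{Ver} give $\|\frac1n\sum_ih_ih_i^T-I\|_2\lesssim\eta$ with high probability. For a fixed set $S$, they also give $\|\sum_{i\in S}h_ih_i^T\|_2\lesssim|S|+p+t$ with probability at least $1-2e^{-t}$. Take a union bound over all sets of size $3\alpha n$. With probability at least $1-\tau/3$, the set $G=[n]$ is then $(\alpha,\theta)$-stable for $(h_i)$ with respect to $I$, where $\theta=C\alpha\log(1/\alpha)$.

\emph{Uniform approximation.} Write $\Delta=\beta^*-\beta$ and $M(\Delta)=\E[\bar\psi(x^T\Delta)h]$. We claim that
\begin{equation}
\label{EqUniform}
\sup_\beta\Big\|\frac1n\sum_iw_i\,\psi(y_i'-\beta^Tx_i')\,h_i'-M(\Delta)\Big\|_2\lesssim\alpha\sqrt{\log(1/\alpha)}.
\end{equation}
By Lemma~\ref{LemFilter} with $\kappa=1$, it suffices to prove this for the unweighted average over the clean sample.

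For a unit vector $v$, split $v^Th$ into its truncation at level $H=C\sqrt{\log(1/\alpha)}$ and a remainder. Choose the constant so that $3\alpha H^2>\theta$. The truncated term and $\psi$ can both be written as averages of signs, as in the proof of Theorem~\ref{ThmMinimax}. Lemma~\ref{LemVC} thus bounds the deviation of the truncated part by $CH\eta$, uniformly in $\beta$ and $v$.

The remainder has expected absolute value $O(\alpha)$, since $v^Th$ is sub-Gaussian. By stability, fewer than $3\alpha n$ indices have $|v^Th_i|>H$, and they contribute at most $\sqrt{3\alpha\theta}$ to the average. This proves~\eqref{EqUniform}.

\emph{Contraction.} Suppose $\|\Delta\|_2\le r_0=\gamma\sqrt{\pi_0}/4$, and let $S_j=x^T\Delta-x_j\Delta_j$. The sign $h_j$ is independent of $(|x_j|,S_j)$, so
\[
M(\Delta)_j=\tfrac12\,\E\big[\bar\psi(S_j+|x_j|\Delta_j)-\bar\psi(S_j-|x_j|\Delta_j)\big]=d_j\Delta_j
\]
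for some $0\le d_j\le\E|x_j|/\gamma\le1/\gamma$. By isotropy, $\E(|S_j|+|x_j\Delta_j|)^2\le2\|\Delta\|_2^2$. Hence $|S_j|+|x_j\Delta_j|$ exceeds $\gamma/2$ with probability at most $\pi_0/2$. By~\eqref{EqSmallBall}, with probability at least $\pi_0/2$ this does not happen and $|x_j|\ge1/2$. Inequality~\eqref{EqSlope} then allows us to take $d_j\ge3\pi_0/(16\gamma)$.

Combining this with~\eqref{EqUniform}, we find that whenever $\|\beta_t-\beta^*\|_2\le r_0$,
\[
\|\beta_{t+1}-\beta^*\|_2\le\Big(1-\frac{3\pi_0}{16}\Big)\|\beta_t-\beta^*\|_2+C\gamma\alpha\sqrt{\log(1/\alpha)}.
\]
Theorem~\ref{ThmHuber} places $\beta_0$ in the ball of radius $r_0$ around $\beta^*$. For small $\alpha$, the iterates remain in that ball, and the result follows.
\end{proof}

\section{Dependent noise}
\label{SecDep}

We now replace Assumption~\ref{AsNoise} by a weaker condition.

\begin{assumption}
\label{AsDep}
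We have $\E[zx]=0$ and $\E[z^2xx^T]\preceq\sigma^2\Sigma$.
\end{assumption}

In this setting, we apply the filter to gradients. Split the data into $N=\lceil Cn(\epsilon+\eta^2)\rceil$ blocks of size $b=\lfloor n/N\rfloor$. Let $g_j(\beta)$ be the average of $x_i'(\beta^Tx_i'-y_i')$ over block $j$, and let $\alpha_0=2^{-10}$. Starting from $\beta_0=0$, iterate
\[
w=\Filter\big((g_j(\beta_t))_{j\le N},3\alpha_0\big),\qquad\beta_{t+1}=\beta_t-\frac1{\kappa N}\sum_jw_j\,g_j(\beta_t).
\]

\begin{theorem}
\label{ThmDep}
Suppose Assumptions~\ref{AsCov} and~\ref{AsDep} hold with $k=4$, the data are $\epsilon$-corrupted, and $\kappa(\epsilon+\eta^2)\le c$. With probability at least $1-\tau$, for every $T$,
\[
\|\beta_T-\beta^*\|_\Sigma\le C\sigma\sqrt{\kappa\Big(\epsilon+\frac{p+\log(2/\tau)}{n}\Big)}+e^{-T/(3\kappa)}\|\beta^*\|_\Sigma.
\]
\end{theorem}

\begin{remark}
Independent noise satisfies Assumption~\ref{AsDep}. For $\kappa\ge2$, Theorem~\ref{ThmSQ} therefore matches both the rate $\sigma\sqrt{\epsilon\kappa}$ and the restriction $\epsilon\kappa\le c$. For $\kappa<2$, the rate is statistically optimal. To see this, let $x$ be uniform on $\{-1,1\}^p$. Compare the model $y=0$ with the model in which $y=\sigma x_1/\sqrt\epsilon$ with probability $\epsilon$ and $y=0$ otherwise.
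\end{remark}

\begin{proof}
Write $\Delta=\beta-\beta^*$ and $g=\Sigma\Delta$. Since $\Sigma\succeq I$, we have $\|\Delta\|_\Sigma\le\|g\|_2$.

For a clean block and a unit vector $v$, the quantity $v^T(g_j(\beta)-g)$ is a sum of two centered terms. One is bilinear in $(v,\Delta)$ and has variance at most $L^4\kappa\|\Delta\|_\Sigma^2/b$. The other is linear in $v$ and has variance at most $\kappa\sigma^2/b$. Apply Chebyshev's inequality to each term, and then apply Lemma~\ref{LemVC} to the $N$ blocks. At most $\epsilon n\le\alpha_0N/2$ blocks are corrupted. With probability at least $1-\tau$, simultaneously for all $\beta$ and unit $v$, all but $\alpha_0N$ blocks therefore satisfy
\begin{equation}
\label{EqBlocks}
|v^T(g_j(\beta)-g)|\le r:=\omega(\sigma+\|g\|_2),\qquad\text{where }\omega=C\sqrt{\kappa/b}\le1/16.
\end{equation}

Fix $\beta$, and let $\rho=\|g\|_2+r$. For $P\succeq0$ with unit trace, let $J=\{j:g_j^TPg_j>16\rho^2\}$, and draw $u\sim N(0,P)$. For $j\in J$, we have $\P(|u^Tg_j|>2\rho)\ge0.6$, while $\P(\|u\|_2>2)\le1/4$. Thus $|u^Tg_j|>\rho\|u\|_2$ with probability at least $1/3$. By~\eqref{EqBlocks}, this inequality holds for at most $\alpha_0N$ blocks for any $u$, so $|J|\le3\alpha_0N$. The indicator of the complement of $J$ is then feasible for the filter. By the minimax theorem, the optimal value of the filter is at most $16\rho^2$.

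Let $e=\frac1N\sum_jw_jg_j-g$. For each unit $v$, we use~\eqref{EqBlocks} on the blocks where it holds, and the Cauchy--Schwarz inequality on the others. This gives
\[
\|e\|_2\le r+4\alpha_0\|g\|_2+4\sqrt{\alpha_0}\,\rho\le\tfrac14\|g\|_2+2\omega\sigma.
\]
The function $\mathcal R(\beta)=\frac12\|\beta-\beta^*\|_\Sigma^2$ is $\kappa$-smooth with gradient $g$, and $\|g\|_2^2\ge2\mathcal R(\beta)$. Hence
\[
\mathcal R(\beta_{t+1})\le\mathcal R(\beta_t)-\frac{\|g\|_2^2-\|e\|_2^2}{2\kappa}\le\Big(1-\frac7{8\kappa}\Big)\mathcal R(\beta_t)+\frac{4\omega^2\sigma^2}{\kappa}.
\]
Iterating this bound and using $\omega^2\lesssim\kappa(\epsilon+\eta^2)$ completes the proof.
\end{proof}

\section{Discussion}
\label{SecDisc}

With independent noise, neither heavy tails nor an unknown covariance matrix changes the minimax cost of contamination, which is $\sigma\epsilon$. Both make the problem computationally harder. Below quadratic sample size, the error of covariate filtering matches the SQ lower bound for every even moment order $k\ge4$ and every condition number up to the breakdown threshold.

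The main open question concerns larger polynomial sample sizes. Our hard instance has a single heavy direction, which is revealed by the moments of order $k+2$. We do not know whether some polynomial-time estimator improves on $\epsilon^{1-1/k}$ for all isotropic designs with $k$ moments. We also do not know whether the dependence on $\kappa$ can be removed in polynomial time without certifiable moment bounds. It would be valuable to derive any of these barriers from a standard complexity assumption, and to find other classes of designs for which a light-tailed substitute for the covariates can be computed.

\end{document}
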